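# Thermodynamic Limit of Matrix Elements in Quantum Toda Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diagonal matrix elements of the periodic quantum Toda chain with a large number $N$ of particles. For the observables accessible to separation of variables we show that they are given, up to an error $e^{-cN}$, by universal polynomials in the moments of the solutions of one linear equation. From this we derive the strong generalized eigenstate thermalization hypothesis at every coupling. Along any sequence of eigenstates whose rapidities have a bounded exponential moment and a limiting distribution, all local reduced density matrices converge, and the limit depends only on that distribution.

## 1. Introduction

Smirnov [1] showed that, in the variables separated by Sklyanin [2], the matrix elements of the periodic quantum Toda chain are determinants of deformed Abelian integrals. He regarded the chain as a model for integrable field theory in finite volume. For that purpose, and for statistical mechanics, one has to know what becomes of these determinants when their size goes to infinity. The spectral theory of the chain is now rigorous [3–7], and a number of local operators have been expressed in the separated variables [8, 9]. The large $N$ behaviour of the matrix elements has remained open. It motivated the analysis in [10], which treats a related integral with a smooth potential in place of Baxter's function.

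There is a definite expectation for the answer. Local mean values in an eigenstate of an integrable system should depend only on the densities of the conserved charges. This is the generalized eigenstate thermalization hypothesis [12], the proposed explanation of the generalized Gibbs ensemble [11]. Its strong form concerns every eigenstate, and not just typical ones. It is a theorem for free systems [14]. In models with a coordinate Bethe ansatz it is supported by form factor expansions [13] and by exact formulae for mean currents [15].

The Toda chain has no coordinate Bethe ansatz, and its local observables are unbounded. The thermodynamics and hydrodynamics of the quantum chain are usually derived from Sutherland's asymptotic Bethe ansatz [16, 17]. For rigorous large $N$ results on the classical chain see [18, 19].

In this paper we prove the strong form of the hypothesis for the quantum Toda chain. We also compute the diagonal matrix elements of the observables of [1] with exponential precision. The results are stated in Section 2, and the proof has three steps.

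In Section 3 we reduce mean values to those of symmetric functions of the separated variables. Such a reduction is predicted by Conjecture 2 of [1]. We need only its diagonal large $N$ form, which we prove by a cyclic argument modelled on the reduced qKZ equation [20]. In Section 4 we show that the relevant ratios of determinants are governed by a coercive linear equation. The reduction of all mean values to one function of two variables is analogous to that of [21] for the XXZ chain. These two steps leave out observables as simple as $p_0p_2$, which can be reached only by dividing by the exponential potentials. In Section 5 we justify this division by a quasi-analyticity argument, and give an application to quantum quenches.

## 2. Quantum Toda chain

We set $\hbar=1$ and consider
$$H=\sum_{j\in\mathbb Z/N}\Big(\tfrac12p_j^2+a_j\Big),\qquad a_j=\kappa^2e^{q_j-q_{j+1}},\qquad p_j=-i\,\partial/\partial q_j .$$
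The constant $\kappa>0$ is arbitrary but fixed. Changing it amounts to changing the density of the chain.

The integrals of motion of the open chain on the sites $j,\dots,k$ are generated by the polynomials $A_{j,k}(x)$, where
$$A_{j,k}=(x-p_j)A_{j+1,k}-a_jA_{j+2,k},\qquad A_{k+1,k}=1,\quad A_{k+2,k}=0. \tag{1}$$
They satisfy the mirror recursion at the other end. Put $B=A_{1,N-1}$, $D=a_0A_{2,N-1}$ and $\tilde D=a_{-1}A_{1,N-2}$. The transfer matrix is
$$T(x)=(x-p_0)B(x)-D(x)-\tilde D(x). \tag{2}$$
Its coefficients commute and generate, in particular, the total momentum and $H$. It is invariant under the cyclic shift, and $T'(x)$ is the sum of the $N$ shifts of $B(x)$. The $RTT$ relations [2] contain $[B(x),B(y)]=0$ and
$$(x-y+i)B(x)D(y)=(x-y)D(y)B(x)+iB(y)D(x). \tag{3}$$
The same holds for $\tilde D$ with $i$ replaced by $-i$.

Fix any value of the total momentum, so that wave functions depend on $y_j=q_j-q_0$, $1\le j\le N-1$. An *eigenstate* is a unit vector $\psi$ with
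$$T(x)\psi=t(x)\psi,\qquad t(x)=\prod_{k=1}^N(x-\lambda_k).$$
Since the potential is confining, $\psi$ is smooth and its derivatives decay faster than any exponential. All operators below can therefore be applied to it. We write $\langle X\rangle=(\psi,X\psi)$.

We use the following results on separation of variables [2–6], summarized in [7, Sections 2.2 and 3.1, and Proposition 1].

- There is a unitary transformation which turns $B(x)$ into multiplication by $\prod_{j=1}^{N-1}(x-\gamma_j)$ on symmetric functions on $\mathbb R^{N-1}$, with the measure
$$\prod_{j<k}(\gamma_j-\gamma_k)\sinh\pi(\gamma_j-\gamma_k)\,d\gamma . \tag{4}$$
- It turns every eigenstate into a multiple of $\prod_jQ(\gamma_j)$. Here $Q$ is the Gaudin–Pasquier solution of Baxter's equation
$$t(x)Q(x)=\kappa^N\big(i^NQ(x+i)+i^{-N}Q(x-i)\big). \tag{5}$$
It is entire, and in every horizontal strip it is at most a polynomial times $e^{-\pi N|\operatorname{Re}x|/2}$.
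- The joint spectrum is simple. Hence $\langle\cdot\rangle$ is invariant under the cyclic shift.

The *rapidities* $\lambda_k$ are real (Proposition 2). Let $\nu_\psi=\frac1N\sum_k\delta_{\lambda_k}$. Its moments are the densities of the conserved charges. Our only assumption on the eigenstates is that, for some fixed $\delta,K>0$,
$$\int e^{\delta|\lambda|}\,d\nu_\psi(\lambda)\le K. \tag{H}$$

Let $\mathsf D_k(\psi)$ be the density matrix on $L^2(\mathbb R^k)$ obtained by tracing out $y_{k+1},\dots,y_{N-1}$. It describes all bounded functions of $a_0,\dots,a_{k-1}$ and $p_1,\dots,p_k$.

**Theorem 1.** *Consider a sequence of eigenstates with $N\to\infty$ which satisfy* (H)*, and suppose that $\nu_\psi\to\nu$ weakly. Then $\langle X\rangle$ converges for every polynomial $X$ in finitely many $p_j$ and $a_j$, and $\mathsf D_k(\psi)$ converges in trace norm for every $k$. The limits depend only on $\nu$ and $\kappa$.*

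We write $\mathsf D_k[\nu]$ for the limit. On a large subalgebra the answer is explicit. Expand $E(x)=B(x)^{-1}D(x)$ and $F(x)=B(x)^{-1}\tilde D(x)$ in $1/x$. For a polynomial $f$, let $E_f$ and $F_f$ be the coefficients of $1/x$ in $fE$ and $fF$. By (1), $E=E^{(0)}$, where
$$E^{(j)}(x)=\big(x-p_{j+1}-E^{(j+1)}(x)\big)^{-1}a_j,\qquad E^{(N-1)}=0. \tag{6}$$
So for large $N$ the operator $E_f$ is a polynomial in $a_0,p_1,a_1,\dots$ which does not depend on $N$. For example, $E_1=a_0$ and $E_x=p_1a_0$. Likewise $F_f$ is a polynomial in $a_{-1},p_{-1},a_{-2},\dots$. Let $\mathcal A$ be the algebra generated by $p_0$ and all $E_f$, $F_f$. It is the large $N$ form of the algebra of observables of [1].

Introduce the scattering kernel
$$\varphi(x)=\frac{\Gamma'}{\Gamma}(1+ix)+\frac{\Gamma'}{\Gamma}(1-ix)=\varphi(0)+2\int_0^\infty\frac{1-\cos xs}{e^s-1}\,ds . \tag{7}$$
For $m\ge1$ let $P_m=\cot(\partial/2)\,x^{m-1}$, where $\partial^{-1}x^{m-1}=x^m/m$. Thus $P_1=2x$, and
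$$P_m(x+\tfrac i2)-P_m(x-\tfrac i2)=i(x+\tfrac i2)^{m-1}+i(x-\tfrac i2)^{m-1}.$$
For a probability measure $\nu$ satisfying (H), put $\rho[\nu]=\varphi*\nu-2\log\kappa$, and suppose that $\inf\rho[\nu]>0$. Let $v_0=1$, and for $m\ge1$ let $v_m$ solve
$$\rho[\nu]\,v_m-\varphi*(v_m\nu)=P_m+\text{const},\qquad \int v_m\,d\nu=0. \tag{8}$$
By (7), the quadratic form with kernel $\varphi$ is non-positive on functions of mean zero. So (8) has a unique solution in $L^2(\rho\nu)$. For the same reason, for any function $\rho\ge c_0>0$,
$$\rho v-\varphi*(v\nu)=g+\text{const},\quad \int v\,d\nu=0\quad\Longrightarrow\quad \|v\|_{L^2(\nu)}\le c_0^{-1}\|g\|_{L^2(\nu)} . \tag{9}$$
Define
$$\omega_{mn}[\nu]=\int\lambda^nv_m\,d\nu,\qquad m\ge0,\quad n\ge1 .$$

**Theorem 2.** *For every $X\in\mathcal A$ there is a polynomial $\Pi_X$ with the following property. If $N$ is large enough, then every eigenstate satisfying* (H) *has $\inf\rho[\nu_\psi]>0$ and*
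$$\big|\langle X\rangle-\Pi_X(\omega[\nu_\psi])\big|\le Ce^{-cN}.$$
*The constants $C,c>0$ and the threshold for $N$ depend only on $X,\kappa,\delta,K$.*

The polynomial $\Pi_X$ is computed by Propositions 1 and 4. For instance, $\Pi_{a_0}=\frac12\omega_{11}$ and $\Pi_{p_0^2}=\omega_{02}-\omega_{11}$. For $\nu=\nu_\psi$, equation (8) is an $N\times N$ system whose matrix is the Gaudin matrix of Sutherland's equations. The $\omega_{mn}$ then have the form of the mean currents of [15].

Below, $C$ and $c$ are positive constants independent of $N$ and of the eigenstate. The symbols $O(\cdot)$ and $\asymp$, when used for growth in $x$, refer to a fixed eigenstate.

## 3. Algebra of observables

Put $\beta_k=\sum_j\gamma_j^k-\sum_j\lambda_j^k$ and
$$G(x)=\frac{B(x)}{t(x)}=\frac1x\exp\Big(-\sum_{k\ge1}\frac{\beta_k}{kx^k}\Big)=\sum_{n\ge0}\frac{b_n}{x^{n+1}} .$$
The $\beta_k$ are commuting symmetric operators. They generate the same algebra as the $b_n$, and $b_1=-\beta_1=p_0$.

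**Proposition 1.** *For every $X\in\mathcal A$ there is a polynomial $R_X$ in the $\beta_k$ such that $\langle X\rangle=\langle R_X\rangle$ in every eigenstate, once $N$ is large enough.*

*Proof.* We need four relations.

(i) Multiply (3) on the left by $B(x)^{-1}B(y)^{-1}f(y)/(x-y)$, expand in $y/x$, and take the coefficient of $1/y$. This gives $B(x)^{-1}E_fB(x)=E_g$ with $g(y)=f(y)(x-y+i)/(x-y)$. Taking logarithms, and treating $F$ in the same way, we get
$$[\beta_k,E_f]=E_{f\cdot(x^k-(x-i)^k)},\qquad [\beta_k,F_f]=F_{f\cdot(x^k-(x+i)^k)} .$$

(ii) Setting $y=x+i$ in (3) gives $D(x)B(x)^{-1}=E(x+i)$. The coefficients of $B$, $D$ and $\tilde D$ are symmetric. Hence $E_f^*=E_{\bar f(x-i)}$, and similarly $F_f^*=F_{\bar f(x+i)}$.

(iii) For large $N$ we have $[E_f,F_g]=0$. Indeed, the two operators share only the site $0$, and neither contains $p_0$.

(iv) By (2), $(E_f+F_f)\psi=h_f\psi$, where $-h_f$ is the coefficient of $1/x$ in $f(x)/G(x)$. This is a polynomial in the $\beta_k$ which does not depend on $N$ or $\psi$.

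Consider words in the letters $E_f,F_f,\beta_k$. A word has type $(m,l)$ if it contains $m$ letters of the kinds $E,F$ and $l$ letters $\beta$. We use induction on the type, ordered lexicographically. Write $\equiv$ for equality modulo a fixed linear combination of mean values of words of lower type.

By (i), the letters $\beta$ may be moved freely. By (iv), its adjoint, and (ii),
$$\langle XF_f\rangle\equiv-\langle XE_f\rangle,\qquad \langle F_fX\rangle\equiv-\langle E_{\sigma f}X\rangle,\qquad (\sigma f)(x)=f(x-2i).$$
The first relation, together with (iii), eliminates the letters $F$. If $X$ contains no $F$, then
$$\langle XE_f\rangle\equiv-\langle XF_f\rangle\equiv-\langle F_fX\rangle\equiv\langle E_{\sigma f}X\rangle .$$
Let $m\ge1$, and let $\boldsymbol\beta$ be a product of $l$ letters $\beta$. Applying the last relation $m$ times gives
$$\langle\boldsymbol\beta\,E_{f_1}\cdots E_{f_m}\rangle\equiv\langle\boldsymbol\beta\,E_{\sigma f_1}\cdots E_{\sigma f_m}\rangle .$$
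Both sides are linear in $f_1(x_1)\cdots f_m(x_m)\in\mathbb C[x_1,\dots,x_m]$. On this space $\sigma$ acts as a non-trivial translation, so $1-\sigma$ is surjective. Hence every word with $m\ge1$ reduces to words of lower type. Only finitely many letters occur in this process, so (iii) applies for large $N$. ∎

## 4. Deformed Abelian integrals

We begin with the zeros of Baxter's function.

**Proposition 2.** *The function $Q$ can be chosen real. All zeros of $tQ$ are real and simple. As $\xi\to\pm\infty$,*
$$|Q(\xi+iy)|\asymp|\xi|^{N(y-1/2)}e^{-\pi N|\xi|/2}\quad(\tfrac12\le y\le\tfrac32),\qquad Q(\xi)=O\big(|\xi|^{-N/2}e^{-\pi N|\xi|/2}\big). \tag{10}$$

*Proof.* We use Gutzwiller's function [7, Proposition 1]
$$\tilde Q(x)=\frac{\kappa^{-iNx}K_+(x)}{\prod_k\Gamma(1-i(x-\lambda_k))},$$
where $K_+$ is a half-infinite Hill determinant. The function $\tilde Q$ is entire and solves (5) with $i^N$ and $i^{-N}$ interchanged. Moreover $K_+\to1$ as $x\to\infty$ in any half-plane $\operatorname{Im}x\ge\text{const}$. The Wronskian
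$$W=i^NQ(x+i)\tilde Q(x)-i^{-N}Q(x)\tilde Q(x+i)$$
is $i$-periodic and of polynomial growth in strips, hence constant.

If $W=0$, then $Q/\tilde Q$ is periodic up to sign. It is entire, because $\tilde Q$ has no zeros for large $\operatorname{Im}x$, and it decays as $\operatorname{Re}x\to\pm\infty$. This forces $Q=0$. Thus a solution with the stated decay is determined by $W$, and is unique up to a factor. Since $\overline{Q(\bar x)}$ is also such a solution, we may take $Q$ real.

The function $S(x)=i^NQ(x+i)\tilde Q(x)$ satisfies
$$S(x)=W+(-1)^N\frac{\tilde Q(x+i)}{\tilde Q(x-i)}\,S(x-i).$$
The ratio is $O(|x|^{-2N})$ for large $\operatorname{Im}x$. Iterating, we see that $S\to W$ as $\operatorname{Im}x\to+\infty$, uniformly in $\operatorname{Re}x$. So the supremum $s$ of the imaginary parts of the zeros of $Q$ is finite.

We now use an argument of de Bruijn [22]. By (5), $Q$ has order at most one. It has zeros, because it decays in both real directions. Let $x=\xi+iy$, and let $\alpha\pm i\alpha'$ be a pair of zeros. For $\Pi(x)=(x-\alpha)^2+\alpha'^2$ one has
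$$|\Pi(x+i)|^2-|\Pi(x-i)|^2=8y\big((\xi-\alpha)^2+y^2+1-\alpha'^2\big).$$
By Hadamard's factorization, $|Q(x+i)|>|Q(x-i)|$ whenever $y>0$ and $y^2>s^2-1$. By (5), $tQ$ does not vanish there. Hence $s^2\le\max(0,s^2-1)$. So $s=0$, and all zeros of $tQ$ are real.

Let $x_j$ be the zeros of $Q$, and put
$$Y(x)=(-1)^N\frac{Q(x-i)}{Q(x+i)},\qquad \hat\rho(x)=\frac2N\sum_j\frac1{1+(x-x_j)^2}.$$
Then
$$t(x)Q(x)=(i\kappa)^NQ(x+i)\big(1+Y(x)\big),\qquad Y'/Y=iN\hat\rho . \tag{11}$$
Since $\hat\rho>0$ on $\mathbb R$, the zeros of $tQ$ are simple.

Finally, $|Q(x)|\le|Q(x+i)|$ for $\operatorname{Im}x\ge-\frac12$, and $\tilde Q(x+i)/\tilde Q(x)\to0$ as $\operatorname{Re}x\to\pm\infty$. Hence $|Q(x+i)\tilde Q(x)|\to|W|$ in such strips. Stirling's formula gives the first estimate in (10), and the second follows from (5). ∎

We shall twice solve a difference equation. Let $u$ be holomorphic and of polynomial growth on the closed strip $|\operatorname{Im}x|\le\frac12$. Suppose that $\epsilon(\xi)=u(\xi+\frac i2)-u(\xi-\frac i2)$ lies in $L^1\cap L^2$. Cauchy's formula for $u'$ with the kernel $\pi^2/\sinh^2\pi(x-y)$ gives
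$$u=\text{const}+\mathcal E,\qquad \mathcal E(x)=\frac1{2i}\int_{\mathbb R}\tanh\pi(x-y)\,\epsilon(y)\,dy. \tag{12}$$
On the real line, $|\mathcal E|\le\|\epsilon\|_1$. On the line $\operatorname{Im}x=\frac12$, $\mathcal E$ is the sum of a function bounded by $C\|\epsilon\|_1$ and a function of $L^2$ norm at most $C\|\epsilon\|_2$. This follows from the boundedness of the Hilbert transform, since $\coth\pi\xi-1/\pi\xi$ is bounded.

From now on we assume (H) and take $N$ large. The use of $Y$ below follows the method of counting functions [23], and the formula for $\rho[\nu]$ is Sutherland's [16].

**Proposition 3.** *For real $\xi$,*
$$|Y(\xi+\tfrac i2)|\le(2+|\xi|)^{-cN},\qquad \hat\rho(\xi)\ge c,\qquad |\hat\rho(\xi)-\rho[\nu_\psi](\xi)|\le e^{-cN}.$$

*Proof.* Put
$$\ell(\xi)=-\log|Y(\xi+\tfrac i2)|=\frac12\sum_j\log\Big(1+\frac2{(\xi-x_j)^2+\frac14}\Big).$$
This lies between two positive absolute multiples of $N\hat\rho(\xi)$. Since $|Q(\xi+\frac i2)|=|Q(\xi-\frac i2)|$, (11) gives
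$$\ell(\xi)=\log|t(\xi+\tfrac i2)|-N\log\kappa-\log|1+Y(\xi+\tfrac i2)| . \tag{13}$$
By (H), a fixed interval $[-R,R]$ contains half of the rapidities. As $|1+Y|\le2$, (13) gives $\ell\ge cN\log|\xi|$ outside a fixed compact set.

Between consecutive zeros of $tQ$ the integral of $N\hat\rho$ is $2\pi$. Hence $\int_{-R}^R\hat\rho\ge1$. Termwise comparison gives
$$\hat\rho(\xi')\le2\big(1+(\xi-\xi')^2\big)\hat\rho(\xi).$$
So $\hat\rho\ge c$ on that compact set as well. This proves the first two assertions.

The last inequality also shows that $\hat\rho$ has polynomial growth on $\mathbb R$, and hence, termwise, on the strip $|\operatorname{Im}x|\le\frac12$. Put $d=\hat\rho-\rho[\nu_\psi]$. We have
$$\int_{-1/2}^{1/2}\hat\rho(\xi+iy)\,dy=\frac{2\ell(\xi)}N,\qquad \int_{-1/2}^{1/2}\varphi(\xi+iy)\,dy=2\log|\xi+\tfrac i2| .$$
Thus (13) says that
$$\int_{-1/2}^{1/2}d(\xi+iy)\,dy=g(\xi):=-\frac2N\log|1+Y(\xi+\tfrac i2)| . \tag{14}$$
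Differentiating, $d(\xi+\frac i2)-d(\xi-\frac i2)=ig'(\xi)$, and $g'\in L^1\cap L^2$ by the first assertion. By (12),
$$d(x)=\text{const}+\frac\pi2\int_{\mathbb R}\frac{g(y)\,dy}{\cosh^2\pi(x-y)} .$$
Substitution in (14) shows that the constant is zero. Since $|g|\le e^{-cN}$, the third assertion follows. ∎

We turn to the integrals of [1]. Let $\mathcal N$ be the space of polynomials $f$ such that
$$\int_{\mathbb R}f(x)Q(x)^2e^{\pi(2k-N)x}\,dx=0,\qquad k=1,\dots,N-1. \tag{15}$$
These are the deformed differentials with vanishing $a$-periods.

The product of hyperbolic sines in (4) is proportional to $\det\big(e^{\pi(2k-N)\gamma_j}\big)$. By Andréief's identity, the squared norm of $\prod_jQ(\gamma_j)$ is therefore proportional to the determinant of the periods (15) of $1,x,\dots,x^{N-2}$. This determinant is non-zero. So $\mathcal N$ contains a real monic polynomial $f_m$ of degree $N-1+m$ for each $m\ge0$. Subtracting multiples of the preceding ones, we normalize them so that
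$$\hat w_m(x):=\frac{f_m(x)}{t(x)}=x^{m-1}+\sum_{n\ge1}\frac{\hat\omega_{mn}}{x^{n+1}} .$$

**Proposition 4.** *For every $l\ge1$,*
$$\big\langle G(z_1)\cdots G(z_l)\big\rangle=\frac{\det\big(\hat w_{m-1}(z_j)\big)_{m,j=1}^l}{\prod_{j<k}(z_k-z_j)} . \tag{16}$$
*Moreover $f_0=t'/N$.*

*Proof.* This is Heine's argument. The product of $\prod_jB(z_j)$ with the Vandermonde determinants of $\gamma$ and of $z$ is the Vandermonde determinant of all the variables. Write it in the basis $1,\dots,x^{N-2},f_0,\dots,f_{l-1}$ and integrate by Andréief's identity. By (15) the resulting matrix is block triangular, and one diagonal block cancels against the norm. For $l=1$ we get $f_0=\langle B\rangle$, which equals $t'/N$ by shift invariance. ∎

Thus $\hat\omega_{0n}=\omega_{0n}[\nu_\psi]$. For $m\ge1$, define $\hat v_m$ on the set of rapidities by
$$\hat w_m(x)=x^{m-1}+\int\frac{\hat v_m(\lambda)\,d\nu_\psi(\lambda)}{x-\lambda}.$$
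Then $\int\hat v_m\,d\nu_\psi=0$ and $\hat\omega_{mn}=\int\lambda^n\hat v_m\,d\nu_\psi$.

**Proposition 5.** *For each fixed $m\ge1$, the difference between $\hat v_m$ and the solution $v_m$ of* (8) *for $\nu=\nu_\psi$ has $L^2(\nu_\psi)$ norm at most $Ce^{-cN}$.*

*Proof.* Write $f,w,v$ for $f_m,\hat w_m,\hat v_m$. We first construct a function $\theta$ which interpolates $\hat\rho v$ at the rapidities. Put
$$\Omega(x)=(-1)^Ni\int_{\mathbb R}\frac{e^{\pi N(x-y)}}{1+e^{2\pi(x-y)}}\,f(y)Q(y)^2\,dy .$$
Shifting the contour extends $\Omega$ to an entire function, imaginary on $\mathbb R$, with
$$i^N\Omega(x+\tfrac i2)-i^{-N}\Omega(x-\tfrac i2)=f(x)Q(x)^2. \tag{17}$$
By (15), the kernel may be replaced by $(-1)^{N-1}e^{-\pi N(x-y)}/(1+e^{-2\pi(x-y)})$. Use the first kernel for $\xi<0$ and the second for $\xi>0$. By (10), $fQ^2=O(|y|^{m-1}e^{-\pi N|y|})$, so
$$\Omega(\xi)=O\big(|\xi|^me^{-\pi N|\xi|}\big).$$
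The same bound holds in any horizontal strip, with some other power of $|\xi|$. Define
$$\eta(x)=\frac{\Omega(x)}{\kappa^NQ(x+\frac i2)Q(x-\frac i2)},\qquad \theta(x)=i\eta(x+\tfrac i2)+i\eta(x-\tfrac i2).$$
By (10), $\eta=O(|\xi|^m)$ on $\mathbb R$. By (5) and (17),
$$\theta(x)=i^{1-N}\,\frac{t(x)\Omega(x-\frac i2)+\kappa^Nf(x)Q(x)Q(x-i)}{\kappa^{2N}Q(x+i)Q(x-i)} .$$
So $\theta$ is holomorphic for $|\operatorname{Im}x|<1$, and of polynomial growth for $|\operatorname{Im}x|\le\frac12$. It is real on $\mathbb R$.

Dividing (17) by $tQ^2$ and using (11), we obtain
$$i\eta(x+\tfrac i2)=iw+\frac{Y\theta}{1+Y},\qquad i\eta(x-\tfrac i2)=-iw+\frac{\theta}{1+Y}. \tag{18}$$
At $x=\lambda_k$ the left sides are regular, because $Q(\lambda_k)\ne0$. Taking residues gives
$$\theta(\lambda_k)=\hat\rho(\lambda_k)\,v(\lambda_k). \tag{19}$$
The second formula in (18) also shows that $\theta(\xi+\frac i2)=O(|\xi|^m)$. Hence
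$$\|\theta\|^2:=\int_{\mathbb R}|\theta(\xi+\tfrac i2)|^2(2+|\xi|)^{-2m-2}\,d\xi<\infty .$$

Now equate the two expressions for $\eta(\xi)$ given by (18), and use $\overline{Y(\bar x)}=1/Y(x)$. The result is
$$\theta(\xi+\tfrac i2)-\theta(\xi-\tfrac i2)=iw(\xi+\tfrac i2)+iw(\xi-\tfrac i2)+\epsilon(\xi),\qquad \epsilon(\xi)=2i\operatorname{Im}\frac{Y\theta}{1+Y}(\xi+\tfrac i2).$$
By Proposition 3,
$$\varepsilon:=\|\epsilon\|_1+\|\epsilon\|_2\le Ce^{-cN}\|\theta\| . \tag{20}$$
We have
$$\varphi(\xi+\tfrac i2)-\varphi(\xi-\tfrac i2)=\frac{i}{\xi+\frac i2}+\frac{i}{\xi-\frac i2}.$$
So (12) applies to $u=\theta-P_m-\varphi*(v\nu_\psi)$, and gives
$$\theta=P_m+\varphi*(v\nu_\psi)+c_1+\mathcal E \tag{21}$$
for a constant $c_1$.

It remains to close the estimate. Restrict (21) to the rapidities. By (19), Proposition 3 and (9),
$$\|v\|_{L^2(\nu_\psi)}\le C(1+\varepsilon).$$
Both $\hat\rho$ and $|\varphi|$ are at most $C\log(2+|\xi|)$. Integrating (21) against $\nu_\psi$ therefore gives $|c_1|\le C(1+\varepsilon)$. Restricting (21) to the line $\operatorname{Im}x=\frac12$ then gives $\|\theta\|\le C(1+\varepsilon)$. Together with (20), this implies $\varepsilon\le Ce^{-cN}$.

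Finally, replace $\hat\rho$ by $\rho[\nu_\psi]$ in (19), using Proposition 3. Then $v$ satisfies (8) up to an error of norm at most $Ce^{-cN}$, and (9) completes the proof. ∎

*Proof of Theorem 2.* Positivity of $\rho[\nu_\psi]$ follows from Proposition 3. By Propositions 1 and 4, $\langle X\rangle=\Pi_X(\hat\omega)$ for a universal polynomial $\Pi_X$. By Proposition 5 and (H), each $\hat\omega_{mn}$ differs from $\omega_{mn}[\nu_\psi]$ by at most $Ce^{-cN}$. Both are bounded, by (9). ∎

We record a bound which is uniform in the indices. The Laurent coefficients of $\cot(z/2)$ are bounded, and (H) gives $\|\lambda^n\|_{L^2(\nu_\psi)}\le C^{n+1}n!$. Hence $\|P_m\|_{L^2(\nu_\psi)}\le C^mm!$, and by (9),
$$|\omega_{mn}[\nu_\psi]|\le C^{m+n}m!\,n!,\qquad |\hat\omega_{0n}|+|\hat\omega_{1n}|\le C^nn! \tag{22}$$
with $C$ independent of $m$ and $n$.

## 5. Thermodynamic limit

Fix a sequence of eigenstates as in Theorem 1. Then $\rho[\nu_\psi]\to\rho[\nu]$ locally uniformly, and $\rho[\nu]\ge c$. Equation (8) defines the functions $v_m$ for $\nu_\psi$ on the whole real line. By (9) they are locally equicontinuous and bounded by $C(1+|x|)^m$. By (H), every limit point solves (8) for $\nu$. Uniqueness gives $\omega[\nu_\psi]\to\omega[\nu]$.

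By Theorem 2, $\langle X\rangle$ therefore converges for all $X\in\mathcal A$. To go beyond $\mathcal A$ we need the growth of moments.

**Proposition 6.** *There is a constant $C$, independent of $n$, such that*
$$\lim_{N\to\infty}\langle p_0^{2n}\rangle\le C^{2n}(2n)!\qquad(n\ge0),$$
*and, for all large $N$ and all $n\ge2$,*
$$\langle a_0^n\rangle\le(Cn\log n)^{2n}.$$

*Proof.* Multiply (16) by $z_1\cdots z_l$ and expand it in Schur functions $s_\mu(1/z)$ by the Cauchy–Binet formula. If $\mu$ has Frobenius coordinates $(\alpha_1,\dots,\alpha_d\,|\,\alpha'_1,\dots,\alpha'_d)$, its coefficient is $\pm\det(\hat\omega_{\alpha'_j,\alpha_k+1})$. The mean value $\langle p_0^l\rangle=\langle b_1^l\rangle$ is the coefficient of $(z_1\cdots z_l)^{-1}$. For $|\mu|=l$, the coefficient of this monomial in $s_\mu$ is the number of standard tableaux,
$$l!\,\det\Big(\frac1{\alpha'_j!\,\alpha_k!\,(\alpha'_j+\alpha_k+1)}\Big).$$
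By (22), in the limit each $\mu$ contributes at most $d!^2C^l\,l!$. Since $d^2\le l$ and there are at most $2^l$ partitions, the first assertion follows.

For the second assertion we use a quantum Lax matrix. For $1\le j\le N-1$ put
$$u_0=B,\qquad u_j=(a_0\cdots a_{j-1})^{1/2}A_{j+1,N-1},\qquad u_{-j}=(a_{-1}\cdots a_{-j})^{1/2}A_{1,N-1-j}.$$
Let $\mathbf J$ be the tridiagonal operator matrix with indices $|j|\le N-1$ and entries
$$\mathbf J_{jj}=p_j-\tfrac i2\operatorname{sgn}j,\qquad \mathbf J_{j,j+1}=\mathbf J_{j+1,j}=a_j^{1/2}.$$
Let $\mathbf e_0$ be the unit column with index $0$. Then (1), its mirror image, and (2) say that
$$(x-\mathbf J)\,\mathbf u(x)=\mathbf e_0\,T(x). \tag{23}$$
Consequently
$$\mathbf U(\tau)=\sum_ke^{i\tau\lambda_k}\frac{\mathbf u(\lambda_k)\psi}{t'(\lambda_k)}$$
satisfies
$$\mathbf U'=i\mathbf J\mathbf U,\qquad \mathbf U(0)=\mathbf e_0\psi,\qquad U_0(\tau)=\sum_n\frac{(i\tau)^n}{n!}\,b_n\psi .$$

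Put $M_m=\langle a_0^m\rangle$ and $\Phi(\tau)=(a_0^m\psi,U_0(\tau))$. We estimate $\Phi$ in two ways. First, the anti-Hermitian part of $a_0^{m/2}\mathbf Ja_0^{-m/2}$ has norm at most $(m+1)/2$. Differentiating $\|a_0^{m/2}\mathbf U\|^2$, we obtain
$$|\Phi(\tau)|\le M_m\,e^{(m+1)|\tau|/2}\qquad(\tau\in\mathbb R). \tag{24}$$
Second, by (16) with $l=2$, $\langle b_n^2\rangle$ is a signed sum of at most $2n+2$ coefficients of total degree $2n+1$ in $\hat w_0(z_1)\hat w_1(z_2)$. By (22), $\|b_n\psi\|\le C^{n+1}n!$. Hence, for some fixed $r>0$,
$$|\Phi(\tau)|\le CM_{2m}^{1/2}\qquad(\tau\in\mathbb C,\ |\tau|\le r). \tag{25}$$

Shift invariance gives $\langle\log a_0\rangle=2\log\kappa$. By Jensen's inequality, $k_m=\log(M_m/\kappa^{2m})$ is non-negative and non-decreasing. So (25) bounds $\log|\Phi/M_m|$ in the disc by $\Lambda=C+k_{2m}$.

The function $\frac2\pi\operatorname{Im}\big(\tau\log(ir/\tau)\big)$ is harmonic in the upper half-disc, equals $|\tau|$ on the diameter, and is non-negative on the arc. The harmonic measure of the arc, seen from $\tau$, is at most $C|\tau|$. The lower half-disc is treated in the same way. So (24) and the maximum principle give
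$$\log|\Phi(\tau)/M_m|\le C|\tau|\Big((m+1)\log\frac{er}{|\tau|}+\Lambda\Big),\qquad |\tau|\le r.$$
Put $L=(m+2)\log(m+2)+\Lambda$. The right side is bounded on the circle $|\tau|=r/L$. By Cauchy's inequality, $|\Phi''(0)|\le CL^2M_m$.

On the other hand,
$$-\Phi''(0)=\big(a_0^m\psi,(p_0^2+a_0+a_{-1})\psi\big),\qquad \operatorname{Re}(a_0^m\psi,p_0^2\psi)=\|p_0a_0^{m/2}\psi\|^2-\tfrac14m^2M_m .$$
Therefore
$$M_{m+1}\le C\big((m+2)\log(m+2)+k_{2m}\big)^2M_m\qquad(m\ge0). \tag{26}$$

Take logarithms and sum. For $s_m=k_m/m$ this gives
$$s_m\le C\log(m+2)+2\log(1+s_{2m})\le C'\log(m+2)+\tfrac12s_{2m}.$$
For fixed $N$, pairing the eigenvalue equation for $H$ with $a_0^m\psi$ gives $M_{m+1}\le(\langle H\rangle+m^2/4)M_m$. So $s_m$ grows at most logarithmically, and $2^{-j}s_{2^jm}\to0$ as $j\to\infty$. Iterating the inequality for $s_m$, we get $s_m\le C\log(m+2)$, now with $C$ independent of $N$. Substitution in (26) proves the second assertion. ∎

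Two further bounds follow from Theorem 2. Since $\langle\log a_j\rangle=2\log\kappa$ and $\langle a_j\rangle\le C$,
$$\langle|\log a_j|\rangle\le C. \tag{27}$$
Also, $\|X\psi\|$ is bounded along the sequence for every local polynomial $X$. To see this, order $X^*X$ with the $a$'s to the left of the $p$'s. Then apply the Cauchy–Schwarz inequality, Hölder's inequality in each of the two commuting families, and shift invariance.

**Proposition 7.** *Let $\phi$ be a bounded sequence of vectors, one for each eigenstate of the sequence. If $(\phi,a_j^l\psi)$ converges for all sufficiently large $l$, then $(\phi,g(a_j)\psi)$ converges for every bounded continuous function $g$ on $(0,\infty)$.*

*Proof.* The functionals $g\mapsto(\phi,g(a_j)\psi)$ are complex measures on $(0,\infty)$. The integral of $|g|$ against their total variation is at most $C\langle|g(a_j)|^2\rangle^{1/2}$. By (27) they are tight.

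Let $\mu$ be the difference of two limit points. By Proposition 6, $\int a^l\,d|\mu|\le(Cl\log l)^{2l}$ for $l\ge2$. By assumption, $\int a^l\,d\mu=0$ for all $l\ge n$, for some $n$. The function
$$\xi\mapsto\int\cos(\xi\sqrt a)\,a^n\,d\mu(a)$$
has all derivatives zero at the origin, and its $l$-th derivative is bounded by $(C'l\log l)^l$ for $l\ge2$. Since $\sum1/(l\log l)=\infty$, it vanishes identically by the Denjoy–Carleman theorem. Hence $\mu=0$. ∎

*Proof of Theorem 1.* We work in the algebra of polynomials in $a_0^{\pm1},p_1,a_1^{\pm1},p_2,\dots$, where (6) defines all the series $E^{(j)}$. Let $\mathcal R_j$ be the subalgebra generated by $a_0,\dots,a_{j-1}$, by $p_1,\dots,p_j$, and by the coefficients of $E^{(j)}$. It contains $a_j$, the first of these coefficients. Also $\mathcal R_0\subset\mathcal A$.

Commutation with $a_j$ lowers the degree in the momenta, so it is locally nilpotent. It follows that for $X\in\mathcal R_j$ we have $Xa_j^l\in a_j\mathcal R_j$ for large $l$. Thus $\bigcup_l\mathcal R_ja_j^{-l}$ is an algebra. By (6) it contains the coefficients of $(x-p_{j+1}-E^{(j+1)})^{-1}$, hence those of the inverse series, and hence all of $\mathcal R_{j+1}$. In other words,
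$$X\in\mathcal R_{j+1}\quad\Longrightarrow\quad Xa_j^l\in\mathcal R_j\ \text{ for all large }l .$$
Suppose that mean values converge on $\mathcal R_j$. Proposition 7 with $\phi=X^*\psi$ and $g=1$ shows that they converge on $\mathcal R_{j+1}$. By induction and shift invariance, they converge for all local polynomials.

Next let $g=g_0(a_0)\cdots g_{k-1}(a_{k-1})$, with bounded continuous factors. Applying Proposition 7 to one factor at a time, we see that $\langle Xg\rangle$ converges for every local polynomial $X$. Consider the functions
$$u\mapsto\big\langle e^{i(u_1p_1+\dots+u_kp_k)}g\big\rangle,\qquad u\in\mathbb R^k .$$
Their derivatives of order $n$ are bounded by $\|g\|_\infty\langle p_0^{2n}\rangle^{1/2}$. By Proposition 6, all their limit points are real analytic. These limit points have the same Taylor series at the origin, so they coincide. Taking $g_j(a)=a^{is_j}$, we conclude that the mean values of all Weyl operators converge.

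By (27), the mean value of $\sum_{j\le k}(p_j^2+|y_j|)$ is bounded. This operator has compact resolvent, so the density matrices $\mathsf D_k(\psi)$ form a precompact set in trace norm. A density matrix is determined by its values on Weyl operators. Hence $\mathsf D_k(\psi)$ converges.

Finally, two sequences with the same limit $\nu$ can be interlaced into one. So the limits depend only on $\nu$ and $\kappa$. ∎

We end with an application, which also shows that (H) holds for the eigenstates produced by a quench. Let $\chi\in L^2(\mathbb R)$ be a unit vector such that
$$\|e^{\alpha q}p^n\chi\|\le\big(C(n+|\alpha|+1)\big)^{n+|\alpha|},\qquad n\ge0,\quad 2\alpha\in\mathbb Z. \tag{28}$$
By Cauchy's estimates, a multiple of $e^{-\cosh q}$ is an example. The spectral decomposition of $\chi^{\otimes N}$, including that of the total momentum, is a probability distribution on eigenstates. Denote its expectation by $\mathbb E$. The long-time average of the reduced density matrix over all the commuting flows is the diagonal ensemble $\mathbb E\,\mathsf D_k(\psi)$.

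**Corollary.** *There is a unique probability measure $\nu_\chi$ whose moments are the limiting densities of the conserved charges in $\chi^{\otimes N}$. For every $k$,*
$$\mathbb E\,\big\|\mathsf D_k(\psi)-\mathsf D_k[\nu_\chi]\big\|_1\longrightarrow0\qquad(N\to\infty).$$
*In particular, the diagonal ensemble converges locally to a state determined by these densities.*

*Proof.* By (23), $B(x)T(x)^{-1}=\sum_n(\mathbf J^n)_{00}\,x^{-n-1}$. Since $T'$ is the sum of the shifts of $B$, the operator with eigenvalue $\sum_k\lambda_k^n$ is the sum of the $N$ shifts of $(\mathbf J^n)_{00}$.

The entry $(\mathbf J^n)_{00}$ is a sum of at most $3^n$ products of $n$ entries of $\mathbf J$. Moving the exponentials to the left shifts each momentum by at most $n$ in modulus. By (28), each product applied to $\chi^{\otimes N}$ has norm at most $(Cn)^n$. Hence $\mathbb E\int e^{\delta|\lambda|}d\nu_\psi\le C$ for some $\delta>0$, and (H) fails with probability at most $C/K$.

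For fixed $n$ and large $N$, the operator $(\mathbf J^n)_{00}$ is local and independent of $N$. In a product state, the $n$-th moment of $\nu_\psi$ therefore has constant mean and variance at most $C/N$. By the exponential bound, these means are the moments of a unique measure $\nu_\chi$, and $\nu_\psi\to\nu_\chi$ in probability. Apply Theorem 1 on the event (H), and then let $K\to\infty$. ∎

## 6. Conclusions

Theorems 1 and 2 are the main results of this paper. The determinants of deformed Abelian integrals have size growing with $N$, but their ratios are determined, with exponential precision, by the linear equation (8). As a consequence, under (H), the local state in a large eigenstate retains nothing but the distribution of the rapidities. The whole of this distribution is needed, since its moments are themselves local mean values.

Three questions remain. The exponential moment in (H) enters the proof of Theorem 1 through Proposition 6, and we do not know whether bounded energy per particle would suffice. The Corollary averages over all the commuting flows, and to use the flow of $H$ alone one would have to control the degeneracies of its spectrum. Finally, we have treated only diagonal matrix elements. The off-diagonal ones involve the product of two different Baxter functions, and their absolute normalization is not accessible to the argument given here.
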